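\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{conjecture}[lem]{Conjecture}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\K}{\mathbf K}
\newcommand{\af}{\mathfrak a}\newcommand{\gf}{\mathfrak g}\newcommand{\pf}{\mathfrak p}
\newcommand{\uf}{\mathfrak u}\newcommand{\Sg}{\mathfrak S}
\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\bs}{\backslash}\newcommand{\wX}{\widetilde X}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}
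\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\FP}{FP}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Trreg}{\operatorname{Tr}_{\mathrm{reg}}}

\begin{document}

\title[Approximation of $L^2$-torsion]{Approximation of $L^2$-torsion for finite coverings of arithmetic locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the regularized analytic torsion of strongly acyclic flat bundles over neat finite coverings of an arithmetic locally symmetric space. We prove that its logarithm, divided by the volume, converges to the $L^2$-torsion whenever the coverings converge to the symmetric space in the sense of Benjamini and Schramm. The reductive group is arbitrary, and the coverings need not be congruence coverings. This settles a conjecture of Matz and M\"uller. For congruence subgroups of simply connected simple groups we save a power of the volume. For principal congruence subgroups and a large spectral gap we obtain the lower order terms, and an error bound which is attained in an example.
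\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the growth of analytic torsion in finite coverings of a non-compact arithmetic locally symmetric space. For compact spaces, Bergeron and Venkatesh \cite{BV} showed that the growth is governed by the $L^2$-torsion, and they deduced exponential growth of torsion in cohomology. Matz and M\"uller \cite{MM23} defined an analytic torsion in the finite volume case, conjectured the same limit formula, and proved it under additional hypotheses. We prove their conjecture in a quantitative form which also covers non-congruence subgroups.

\subsection{Analytic torsion}
Let $G$ be a connected reductive group over $\Q$ of semisimple $\Q$-rank $r$, and put $G_\infty=G(\R)^1$. Let $\K=\K_\infty\K_f$ be a maximal compact subgroup of $G(\A)$, admissible relative to a minimal Levi subgroup $M_0$ \cite[\S1]{Ar81}. Put $\wX=G_\infty/\K_\infty$ and $d=\dim\wX$. As in \cite{MM23}, let $\tau$ be a finite dimensional representation of $G_\infty$ with an admissible inner product, and let $\Delta_p(\tau)$ be the Laplacian on $p$-forms with values in the associated flat bundle.

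Let $\lambda(\tau)\ge0$ be the infimum of the spectra of $\Delta_p(\tau)$ on $\Gamma\bs\wX$, over all $p$ and all torsion free discrete subgroups $\Gamma\subset G_\infty$. We call $\tau$ \emph{strongly acyclic} if $\lambda(\tau)>0$. By \cite[Lemma 4.1]{BV} and Kuga's formula, this holds if $\tau$ is irreducible and not equivalent to its twist $\tau_\theta$ by the Cartan involution.\footnote{The condition $\tau\not\cong\tau_\theta$ is always understood for the irreducible constituents of $\tau$ on the Lie algebra. The lemma of \cite{BV} concerns semisimple groups. A center $\mathfrak z$ adds to the Laplacian a commuting operator which is bounded below by $\|d\tau|_{\mathfrak z\cap\pf}\|^2$, and this gives the reductive case.}
For such $\tau$ and compact coverings $X_j$ with injectivity radius tending to infinity, the Ray--Singer torsion satisfies
\begin{equation}\label{limit}
\lim_{j\to\infty}\frac{\log T_{X_j}(\tau)}{\vol(X_j)}=t^{(2)}_{\wX}(\tau),
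\end{equation}
where $t^{(2)}_{\wX}(\tau)$ is the $L^2$-torsion per unit volume \cite[Theorem 4.5]{BV}. This was extended in \cite{ABB} to uniformly discrete sequences of compact quotients that converge to $\wX$ in the sense of Benjamini and Schramm.

\subsection{The regularized trace of the heat operator}
For an open subgroup $K\subset\K_f$ put $X(K)=G(\Q)\bs(\wX\times G(\A_f)/K)$. The components of $X_0=X(\K_f)$ are the orbifolds $\Gamma_g\bs\wX$, where $\Gamma_g=G(\Q)\cap g\K_fg^{-1}$ and $g\in G(\A_f)$. By a \emph{neat covering} we mean a finite disjoint union
\[
X=\bigsqcup_i\Gamma_i\bs\wX,\qquad \Gamma_i\subset\Gamma_{g_i}\ \text{neat and of finite index},
\]
together with the resulting map $X\to X_0$. Examples are the spaces $X(K)$ with $K$ neat, and their components. No congruence condition is imposed on the $\Gamma_i$.

For a truncation parameter $T$ let $d(T)$ be the minimum of the simple roots on $T$. Let $X^T\subset X$ be the preimage of Arthur's relatively compact truncation of $X_0$ (see Section \ref{sec-prelim}).

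\begin{theo}\label{thm-trace}
Let $X$ be a neat covering and $t>0$. There is a unique polynomial in $T$ which for large $d(T)$ differs from
\[
\int_{X^T}\tr e^{-t\Delta_p(\tau)}(z,z)\,dz
\]
by $O_t\big(\vol(X)(1+\|T\|)^re^{-cd(T)}\big)$, where $c>0$. Denote its value at Arthur's distinguished point $T_*$ \cite[Lemma 1.1]{Ar81} by $\Trreg(e^{-t\Delta_p(\tau)})$. Then:
\begin{enumerate}
\item For $X=X(K)$ this is the regularized trace of \cite{MM23}.
\item As $t\to0$ it has an asymptotic expansion in the functions $t^{j/4}(\log t)^i$, $j\ge j_0$, $0\le i\le i_0$. Each coefficient, and the constant in each remainder, is $O(\vol(X))$.
\item For $t\ge1$ it is $O\big(\vol(X)\,t^re^{-\lambda(\tau)t}\big)$.
\end{enumerate}
All constants are independent of $X$.
\end{theo}

\subsection{Regularized analytic torsion}
Let $\tau$ be strongly acyclic. By Theorem \ref{thm-trace}, the definition of \cite{MM23} makes sense for every neat covering:
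\begin{equation}\label{deftor}
\log T_X(\tau)=\frac12\sum_{p=0}^d(-1)^pp\,\FP_{s=0}\left(\frac1{s\Gamma(s)}\int_0^\infty\Trreg\big(e^{-t\Delta_p(\tau)}\big)t^{s-1}dt\right).
\end{equation}
Here $\FP_{s=0}$ is the constant Laurent coefficient of the meromorphic continuation. The number $t^{(2)}_{\wX}(\tau)$ is given by the same formula, with the pointwise trace of the heat kernel of $\wX$ in place of $\Trreg$.

\subsection{Approximation of $L^2$-torsion}
Write $K_j\to1$ if every open subgroup of $G(\A_f)$ contains almost all $K_j$.

\begin{conjecture}[{Matz--M\"uller \cite[Conjecture 1.4]{MM23}}]\label{conj}
If $\tau$ is irreducible, $\tau\not\cong\tau_\theta$, and the open compact subgroups $K_j$ satisfy $K_j\to1$, then \eqref{limit} holds for $X_j=X(K_j)$.
\end{conjecture}

This was proved in \cite{MM20} for principal congruence subgroups of $\GL(n)$ and $\SL(n)$, and in \cite{MM23} for $\SL(3)$. For general $G$, \cite[Theorem 1.5]{MM23} needs two further hypotheses. First, the intertwining operators must have the properties (TWN) and (BD) of \cite{FLM}. (Property (BD) has recently been established for all groups \cite{GLMS}.) Second, $K_j$ may vary only at a fixed finite set of primes, for lack of bounds on the global coefficients in Arthur's fine geometric expansion. For hyperbolic manifolds, arithmetic or not, \eqref{limit} was obtained in \cite{MP} and \cite{Ra} under conditions on the shapes and sizes of the cusps.

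Our main result needs none of these hypotheses. Let $X_{<R}$ be the set of points of $X$ at which the injectivity radius is less than $R$.

\begin{theo}\label{thm-main}
Let $G$ be any connected reductive group over $\Q$ and let $\tau$ be strongly acyclic. There exist $C,\delta>0$ such that for every neat covering $X$ and every $R\ge0$
\[
\left|\frac{\log T_X(\tau)}{\vol(X)}-t^{(2)}_{\wX}(\tau)\right|\le C\left(\frac{\vol(X_{<R})}{\vol(X)}+e^{-R}\right)^{\delta}.
\]
In particular, \eqref{limit} holds for every sequence of neat coverings which converges to $\wX$ in the sense of Benjamini and Schramm, that is, $\vol((X_j)_{<R})/\vol(X_j)\to0$ for all $R$.
\end{theo}

\begin{cor}\label{cor-conj}
Conjecture \ref{conj} is true.
\end{cor}

Fix a rational embedding $G\subset\GL(q)$ with $\K_f=G(\A_f)\cap\GL(q,\widehat\Z)$, as in \cite[\S2]{FL16}. It defines $G(\Z)$ and the principal congruence subgroups $\K(N)\subset\K_f$. Put $X(N)=X(\K(N))$.

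\begin{cor}\label{cor-power}
Let $G$ be simply connected and $\Q$-simple with $G(\R)$ non-compact, and let $\tau$ be strongly acyclic. There is $\delta>0$ such that for all neat congruence subgroups $\Gamma\subset G(\Z)$
\[
\log T_{\Gamma\bs\wX}(\tau)=t^{(2)}_{\wX}(\tau)\vol(\Gamma\bs\wX)+O\big(\vol(\Gamma\bs\wX)^{1-\delta}\big).
\]
\end{cor}

For $X(N)$ we can say more. Let $r\ge1$, and let $\rho$ be half the sum of the positive $\Q$-roots, counted with multiplicity. Put $\kappa=\min_\beta\rho(\beta^\vee)$, where $\beta$ runs over the highest roots of the irreducible components of the $\Q$-root system.

\begin{theo}\label{thm-sharp}
For every $\nu>\kappa$ there is $\lambda_\nu>0$ such that for $\lambda(\tau)>\lambda_\nu$ and $N\ge3$
\[
\frac{\log T_{X(N)}(\tau)}{\vol(X(N))}=t^{(2)}_{\wX}(\tau)+\sum_{j\ge\kappa}N^{-j}P_j(\log N)+O(N^{-\nu}).
\]
Here $j$ runs over a finite subset of $\frac12\Z$, the polynomials $P_j$ depend only on $\tau$ and $\gcd(N,q!)$, and $\deg P_\kappa\le1$. Thus the error in \eqref{limit} is $O(N^{-\kappa}\log N)$. This bound is attained: for $G=\Res_{\Q(i)/\Q}\SL(2)$ and $\tau=\Sym^m$ with $m$ large, $\deg P_\kappa=1$.
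\end{theo}

The closest earlier result is due to Berland \cite{Be25}, \cite{Be26}, who introduced the assumption of a large gap. He obtained an error $O(N^{-k(G)}(\log N)^a)$, with an explicit integer $k(G)$ and some $a>0$. For general $G$ he assumes (TWN), (BD), and either a conjectural bound for the global coefficients or that $N$ has fixed prime divisors. For $\SL(n)$ one has $\kappa=k(G)=n-1$. For $\SO(n,1)$ with odd $n\ge5$ one has $\kappa=n-1$ and $k(G)=n-2$.

\begin{remark}
We do not know whether Theorem \ref{thm-sharp} holds for every strongly acyclic $\tau$. We prove no limit formula for $\tau\cong\tau_\theta$, where the problem is open already for compact quotients.
\end{remark}

\subsection{Method of proof}
We use neither the spectral side of the trace formula nor the fine geometric expansion. The proof has three steps.

Arthur \cite{Ar85} and Finis and Lapid \cite{FL16} showed that the geometric side is approximated by the integral of the kernel over $X^T$, with an error depending on the level. We first prove that the error per unit volume is uniform in all coverings. The new point is an elementary comparison of sums and integrals over an arbitrary sublattice of a unipotent group (Lemma \ref{lem-const}).

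Next, the heat kernel is positive on the diagonal, so its integral over $X^T$ decays at the rate given by the spectral gap. We take $T$ proportional to $t$ and extrapolate the polynomial to $T_*$. This replaces (TWN) and (BD). Extrapolation in $T$ occurs in \cite{FLM}, and positivity of truncated traces is used in \cite{FL21}.

Finally, the finite part in \eqref{deftor} must be controlled uniformly. We show that under dilation of the test function the unipotent contribution satisfies a differential equation which does not depend on the covering. This replaces the global coefficients. The proof combines an induction in the style of \cite{Ar85} with a classical argument of Harish-Chandra. Related homogeneity properties, in a different setting, appear in work of Chaudouard \cite{Ch}.

Section \ref{sec-prelim} contains the reduction theory that we need. Sections \ref{sec-trunc} and \ref{sec-unip} treat truncation and dilation. Theorem \ref{thm-trace} is proved in Section \ref{sec-heat}, Theorem \ref{thm-main} and its corollaries in Section \ref{sec-approx}, and Theorem \ref{thm-sharp} in Section \ref{sec-princ}.

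\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}
We follow \cite{Ar78} and \cite{FL16}. Parabolic subgroups $P=M_PU_P$ are defined over $\Q$ and contain a fixed minimal one, $P_0=M_0U_0$. The spaces $\af_P$ are taken modulo $\af_G$, so $\dim\af_0=r$. We write $Z=Z^P+Z_P$ according to $\af_0=\af_0^P\oplus\af_P$. The simple roots of $G$ and $M_P$ form the sets $\Delta_0$ and $\Delta_0^P$, and $m_\alpha$ is the multiplicity of a root $\alpha$. The maps $H_P\colon G(\A)\to\af_P$ are the Iwasawa projections, and $H_0=H_{P_0}$. By $\tau_P$ and $\hat\tau_P$ we denote the characteristic functions of the cones on which the simple roots, respectively the fundamental weights, of $P$ are positive. If $r=0$ we put $d(T)=\infty$.

We identify $G(\A)^1$ with $A_G(\R)^0\bs G(\A)=G_\infty\times G(\A_f)$ and put $[G]=G(\Q)\bs G(\A)^1$. For $x=(x_\infty,x_f)$ we write $\Gamma_x=\Gamma_{x_f}$. In the argument of a function on $G_\infty$, $x^{-1}\gamma x$ stands for $x_\infty^{-1}\gamma x_\infty$. The groups $\K_\infty$ and $\K_f$ have volume one, and the measure on $G_\infty$ induces the Riemannian measure on $\wX$.

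Let $\gf=\mathfrak k\oplus\pf$ be the Lie algebra of $G_\infty$ and $B$ the invariant form defining the metric of $\wX$. The norm $\|Y\|^2=-B(Y,\theta Y)$ defines a left invariant metric on $G_\infty$. Let $|g|$ be the distance in $\wX$ from $\K_\infty$ to $g\K_\infty$. The matrix norm satisfies $\|g\|\ll e^{C|g|}$. The letters $c,C$ denote positive constants which may change from line to line. No constant depends on the covering, or on the weight $w$ introduced below.

For $n\ge1$ define $T_n\in\af_0$ by $\alpha(T_n)=n$ for all $\alpha\in\Delta_0$, and let $\square_n$ be the set of $T$ with $n\le\alpha(T)\le2n$ for all $\alpha\in\Delta_0$. By rescaling and equivalence of norms, every polynomial $p$ of degree $\le r$ on $\af_0$ satisfies
\begin{equation}\label{extrap}
|p(T)|\ll(1+\|T\|/n)^r\sup_{\square_n}|p|,\qquad T\in\af_0.
\end{equation}

\subsection{Reduction theory}
Let $\Sg^P$ be the set of $x\in G(\A)^1$ with $\alpha(H_0(x)-T_-)>0$ for all $\alpha\in\Delta_0^P$, and put $\Sg=\Sg^G$. Here $T_-$ is fixed so negative that $P(\Q)\Sg^P=G(\A)^1$ for all $P$. There is a compact set $\cC$ such that $x\in P_0(\Q)e^{H_0(x)}\cC$ for all $x\in\Sg$. For $\phi\ge0$ on $[G]$ one has
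\begin{equation}\label{siegel}
\int_{[G]}\phi(x)\,dx\ll\int_{d(H-T_-)>0}e^{-2\rho(H)}\sup_{H_0(x)=H}\phi(x)\,dH.
\end{equation}
Let $F^P(\cdot,T)$ be the characteristic function of the set of $x$ such that, for all $\gamma\in P(\Q)$, $(T-H_0(\gamma x))^P$ is a positive combination of the $\alpha^\vee$, $\alpha\in\Delta_0^P$. Put $F=F^G$. The truncation $X_0^T$ is given by $F(\cdot,T)=1$. If $d(T)$ is large in terms of $T_-$, then, up to sets of measure zero,
\begin{gather}
F(x,T)=\hat\tau_{P_0}(T-H_0(x))\qquad(x\in\Sg),\label{Fsiegel}\\
\sum_P\sum_{\gamma\in P(\Q)\bs G(\Q)}F^P(\gamma x,T)\,\tau_P(H_P(\gamma x)-T)=1;\label{partition}
\end{gather}
see \cite[\S2.1]{FL16} and \cite[Lemma 6.4]{Ar78}. Also, the volume
\[
v_P(Z)=\int_{\af_P}\tau_P(H)\hat\tau_P(Z-H)\,dH
\]
is a polynomial of degree $\dim\af_P$ for $Z$ in the positive chamber (\cite[\S2]{Ar81}, \cite[Ch.~1]{LW}), and $v_G=1$.

\begin{lem}\label{lem-region}
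Let $y\in G_\infty$. There is an integer $n_0$ with the following property. Let $n\ge n_0$, $d(T)\ge n+n_0$, and $F^P(x,T_n)\tau_P(H_P(x)-T_n)=1$. Then some $x'\in P(\Q)x$ lies in $\Sg$ and satisfies $\alpha(H_0(x'))\ge n$ for all $\alpha\in\Delta_0\setminus\Delta_0^P$. Moreover $F(xy,T)=\hat\tau_P(T-H_P(xy))$.
\end{lem}

\begin{proof}
We may assume $x\in\Sg^P$. Put $H=H_0(x)$. Then $(T_n-H)^P$ is a positive combination of the simple coroots of $M_P$. A root $\alpha\in\Delta_0\setminus\Delta_0^P$ is $\le0$ on these coroots and $>0$ on $(H-T_n)_P$. Hence $\alpha(H)>n$, which is the first claim.

Now $Y=H_0(xy)-H$ is bounded in terms of $y$. By \eqref{Fsiegel} for a more negative $T_-$, we have $F(xy,T)=\hat\tau_{P_0}(Z)$ with $Z=T-H_0(xy)$. For large $n_0$ the vector $T-T_n-Y$ is dominant. Hence $Z^P=(T-T_n-Y)^P+(T_n-H)^P$ is a positive combination of the simple coroots of $M_P$. The fundamental weight of $G$ attached to $\alpha\in\Delta_0^P$ is the sum of the corresponding weight of $M_P$ and a non-negative combination of the fundamental weights of $P$. Therefore $\hat\tau_{P_0}(Z)=\hat\tau_P(Z)$.
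\end{proof}

\subsection{Counting lattice points}
\begin{lem}\label{lem-count}
There is $\eps_0>0$ with the following property. Let $x\in\Sg$, $H=H_0(x)$, $N\ge1$, $\varrho>0$, and assume $\eps:=(\varrho+\varrho^q)/N\le\eps_0$. Then the number of $\gamma\in G(\Q)\setminus\{1\}$ with $x_f^{-1}\gamma x_f\in\K(N)$ and $\|x_\infty^{-1}\gamma x_\infty-1\|\le\varrho$ is
\[
\ll\prod_{\alpha>0}\max\big(1,\eps e^{\alpha(H)}\big)^{m_\alpha}.
\]
It is zero unless $\eps e^{\alpha(H)}\gg1$ for some $\alpha>0$.
\end{lem}

\begin{proof}
We may assume $x\in e^H\cC$. Then $Y=(\gamma-1)/N$ lies in a fixed lattice of rational matrices, and $\|e^{-H}Ye^H\|\ll\eps$. Decompose $Y$ into weight vectors for the maximal split torus. The non-zero components have norm $\gg1$, so their weights $\mu$ satisfy $e^{\mu(H)}\gg1/\eps$. For small $\eps_0$ this gives $\mu(H')>0$, where $H'=H-T_-$. Thus $e^{-sH'}\gamma e^{sH'}\to1$ as $s\to\infty$. Since $H'$ lies in the open positive chamber, $\gamma\in U_0(\Q)$.

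It follows that $Z=(\log\gamma)/N$ is a non-zero element of a fixed lattice in $\uf_0(\Q)$ with $\|\Ad(e^{-H})Z\|\ll\eps$. We count the possible components of $Z$ in each root space.
\end{proof}

Take $N=1$ and $\varrho$ small. We get a neighborhood $V$ of $1$ in $G_\infty$ such that every left translate of $V$ contains $O(e^{2\rho(H)})$ elements of $x_\infty^{-1}\Gamma_xx_\infty$. The set $\{|g|\le R\}$ is covered by $O(e^{CR})$ such translates. So we can fix $A_0$ such that
\[
\Phi(x):=\sum_{\gamma\in\Gamma_x}e^{-A_0|x^{-1}\gamma x|}\ll e^{2\rho(H_0(x))},\qquad x\in\Sg.
\]
The function $\Phi$ is left $G(\Q)$-invariant. Let $x\in\Sg$ and let $d(T)$ be large. By \eqref{Fsiegel}, $F(x,T)=1$ implies $\|H_0(x)\|\ll1+\|T\|$, and $F(x,T)=0$ implies $\|H_0(x)\|\gg d(T)$. With \eqref{siegel} this gives
\begin{equation}\label{major}
\begin{gathered}
F(x,T)\Phi(x)\ll e^{C\|T\|},\qquad \int_{[G]}F(x,T)\Phi(x)\,dx\ll(1+\|T\|)^r,\\
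\int_{[G]}(1-F(x,T))\,dx\ll e^{-cd(T)}.
\end{gathered}
\end{equation}
For $A\ge A_0+1$ let $\cB_A$ be the completion of $C_c^\infty(G_\infty)$ in the norm
\[
\|h\|_A=\sup_ge^{A|g|}\big(|h(g)|+\|\nabla h(g)\|\big).
\]

\section{Truncated traces}\label{sec-trunc}

\subsection{Weights}
We encode a covering by its permutation character. A \emph{weight} is a function $w$ on $G(\A_f)\times G(\Q)$ with the following two properties.
\begin{itemize}
\item $w(\sigma xk,\sigma\gamma\sigma^{-1})=w(x,\gamma)$ for $\sigma\in G(\Q)$ and $k\in\K_f$.
\item For each $x$, $w(x,\cdot)$ is a finite sum $\sum_ic_i\mathbf 1_{\Gamma_i}$, where $c_i\ge0$, $\sum c_i\le1$, and the $\Gamma_i$ are subgroups of finite index in $\Gamma_x$.
\end{itemize}
For a function $h$ on $G_\infty$ put
\[
S_w(x;h)=\sum_{\gamma\in G(\Q)}w(x_f,\gamma)h(x^{-1}\gamma x),\qquad I^T_w(h)=\int_{[G]}F(x,T)S_w(x;h)\,dx,
\]
and let $v(w)=\int_{[G]}w(x_f,1)\,dx$. By \eqref{major}, $|I_w^T(h)|\ll(1+\|T\|)^r\|h\|_A$.

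Let $X=\bigsqcup\Gamma_i\bs\wX$ be a neat covering. Put $d_i=[\Gamma_{g_i}:\Gamma_i]$ and $\deg X=\sum d_i$. Let $w_i$ be the weight supported on $G(\Q)g_i\K_f$ for which $w_i(g_i,\cdot)$ is the average of $\mathbf 1_{\sigma^{-1}\Gamma_i\sigma}$ over $\sigma\in\Gamma_i\bs\Gamma_{g_i}$. Then $w_X=\sum d_iw_i/\deg X$ is a weight, and
\begin{equation}\label{unfold}
\sum_i\int_{\Gamma_i\bs G_\infty}F(xg_i,T)\sum_{\gamma\in\Gamma_i}h(x^{-1}\gamma x)\,dx=\deg(X)\,I^T_{w_X}(h).
\end{equation}
Also $\vol(X)=\deg(X)v(w_X)$, and $v(w_X)$ lies between two positive constants.

\subsection{Constant terms}
Let $P=MU$ and $h\in C_c^\infty(G_\infty)$. Give $U(\R)$ the Haar measure for which $U(\Q)\cap\K_f$ has covolume one. If $w(x,\cdot)=\sum c_i\mathbf 1_{\Gamma_i}$, let $\Lambda_i=\Gamma_i\cap U(\Q)$, and let $\overline\Gamma_i$ be the image of $\Gamma_i\cap P(\Q)$ in $M(\Q)$. Put
\[
\overline w(x,\mu)=\sum_i\frac{c_i\,\mathbf 1_{\overline\Gamma_i}(\mu)}{\vol(\Lambda_i\bs U(\R))},\qquad
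S_{w,P}(x;h)=\sum_{\mu\in M(\Q)}\overline w(x_f,\mu)\int_{U(\R)}h(x^{-1}\mu ux)\,du.
\]
The number $\overline w(x,\mu)$ is the mean density of $w(x,\cdot)$ on the coset $\mu U(\R)$, so it does not depend on the chosen decomposition. As a function of $x$ it is right $\K_f$-invariant and left $U(\Q)$-invariant. By strong approximation it is left $U(\A_f)$-invariant.

Recall that $\K_f\cap P(\A_f)$ is the product of its intersections with $M(\A_f)$ and $U(\A_f)$. For $m\in M(\A_f)$ the lattice $\Gamma_m\cap U(\Q)$ has covolume $\delta_P(m)^{-1}$, where $\delta_P$ is the modulus character. With the product formula it follows that
\[
w_P(m,\mu):=\delta_P(m)^{-1}\overline w(m,\mu)=\sum_i\frac{c_i\,\mathbf 1_{\overline\Gamma_i}(\mu)}{[\Gamma_m\cap U(\Q):\Lambda_i]}
\]
is a weight for the group $M$. For $k\in\K_\infty$ and $m\in M(\R)^1$ put $h_{P,k}(m)=\int_{U(\R)}h(k^{-1}muk)\,du$. A change of variables gives
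\begin{equation}\label{levi}
S_{w,P}(umk;h)=\delta_P(m)\,S_{w_P}(m;h_{P,k_\infty}),\qquad u\in U(\A),\ m\in M(\A),\ k\in\K.
\end{equation}
In particular, $S_{w,P}$ is left $P(\Q)$-invariant.

\begin{lem}\label{lem-const}
Let $x\in\Sg$ satisfy $\alpha(H_0(x))\ge n\ge1$ for all $\alpha\in\Delta_0\setminus\Delta_0^P$. Then, uniformly in $w$,
\[
|S_w(x;h)-S_{w,P}(x;h)|\ll e^{-cn}\Phi(x)\|h\|_{A_0+1}.
\]
\end{lem}

\begin{proof}
We may assume that $\|h\|_{A_0+1}=1$, that $x\in e^H\cC$ with $H=H_0(x)$, and that $w(x_f,\cdot)=\mathbf 1_\Gamma$ for a single subgroup $\Gamma\subset\Gamma_x$.

First let $\gamma\in\Gamma\setminus P(\Q)$, and let $s$ be the Weyl group element of its Bruhat cell. There is $\alpha\in\Delta_0\setminus\Delta_0^P$ whose fundamental weight $\varpi$ is not fixed by $s$. Then $\varpi-s^{-1}\varpi$ is a non-negative combination of simple roots in which $\alpha$ occurs. The standard inequality $\varpi(H_0(\gamma x))\le\varpi(sH)+C$ (see \cite[Ch.~3]{LW}) gives $\varpi(H-H_0(\gamma x))\ge cn-C$. On the other hand $\gamma x\in x\,(x_\infty^{-1}\gamma x_\infty)\K_f$, so $\|H_0(\gamma x)-H\|\ll1+|x^{-1}\gamma x|$. Hence $|x^{-1}\gamma x|\ge cn-C$, and these $\gamma$ contribute $O(e^{-cn}\Phi(x))$ to $S_w$.

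Put $\Lambda=\Gamma\cap U(\Q)$. It remains to compare
\[
\Sigma_1=\sum_{\gamma\in\Gamma\cap P}h(x^{-1}\gamma x)\quad\text{and}\quad
\Sigma_2=\frac1{\vol(\Lambda\bs U(\R))}\int_{\Lambda\bs U(\R)}\sum_{\gamma\in\Gamma\cap P}h(x^{-1}\gamma ux)\,du,
\]
since $\Sigma_2=S_{w,P}(x;h)$. As $x_f$ lies in a compact set, $\Lambda_0=\Gamma_x\cap U(\Q)$ is one of finitely many lattices in $U(\R)$. For each of them fix a finite generating set and a bounded fundamental domain $\mathcal D$. Put $\eps=e^{-n}$. The norm of $\Ad(x_\infty^{-1})$ on $\uf$ is $O(\eps)$. Therefore, if $v\in\Lambda_0$ has word length $<\ell$,
\begin{equation}\label{short}
\dist(x_\infty^{-1}ux_\infty,1)\ll\eps\ell\qquad\text{for }u\in\{v\}\cup v\mathcal D.
\end{equation}
Let $m=[\Lambda_0:\Lambda]$ and $\ell=\min(m,\lceil1/\eps\rceil)$, so that $\eps\ell\le2$. The Schreier graph of $\Lambda\bs\Lambda_0$ is connected. Hence there are $v_1,\dots,v_\ell\in\Lambda_0$ of word length $<\ell$ with distinct cosets $\Lambda v_i$. The sets $\Gamma v_i\subset\Gamma_x$ are disjoint, and \eqref{short} shows that
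\begin{equation}\label{sparse}
\sum_{\gamma\in\Gamma}e^{-A_0|x^{-1}\gamma x|}\ll\frac1\ell\sum_{i=1}^\ell\sum_{\gamma\in\Gamma}e^{-A_0|x^{-1}\gamma v_ix|}\le\frac{\Phi(x)}\ell.
\end{equation}
If $\ell=m$, then $\bigcup v_i\mathcal D$ is a fundamental domain for $\Lambda$. The mean value theorem, \eqref{short} and \eqref{sparse} give $|\Sigma_1-\Sigma_2|\ll\eps\ell\cdot\Phi(x)/\ell=\eps\Phi(x)$.

If $\ell<m$, then $\ell\ge1/\eps$ and both terms are small. Indeed, $|\Sigma_1|\ll\eps\Phi(x)$ by \eqref{sparse}, and
\[
|\Sigma_2|\le\frac1{m\vol(\mathcal D)}\int_{\mathcal D}\sum_{\gamma\in\Gamma_x}|h(x^{-1}\gamma ux)|\,du\ll\frac{\Phi(x)}m\le\eps\Phi(x).\qedhere
\]
\end{proof}

\subsection{Approximation by polynomials}
Fix $y\in G_\infty$ and put $h^y(g)=h(ygy^{-1})$. Then $I_w^T(h^y)=\int_{[G]}F(xy,T)S_w(x;h)\,dx$. Let $n\ge n_0$ and $d(T)\ge n+n_0$. By \eqref{partition} at $T_n$ and Lemma \ref{lem-region}, this integral equals
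\[
\sum_P\int_{P(\Q)\bs G(\A)^1}F^P(x,T_n)\,\tau_P(H_P(x)-T_n)\,\hat\tau_P(T-H_P(xy))\,S_w(x;h)\,dx.
\]
We replace $S_w$ by $S_{w,P}$ in the term indexed by $P$. By Lemmas \ref{lem-region} and \ref{lem-const} the total error is $O\big(e^{-cn}\|h\|_{A_0+1}\int_{[G]}F(xy,T)\Phi(x)\,dx\big)$. Since $\Phi(xy^{-1})\ll_y\Phi(x)$, it is controlled by \eqref{major}. Now write $x=umk$, and use \eqref{levi} and $H_P(xy)=H_P(m)+H_P(k_\infty y)$. With compatible measures on the Levi subgroups we obtain
\begin{equation}\label{basic}
\begin{split}
I_w^T(h^y)={}&\sum_P\int_{\K_\infty}v_P\big(T-T_n-H_P(ky)\big)\,I^{T_n^P}_{w_P}(h_{P,k})\,dk\\
&+O_y\big((1+\|T\|)^re^{-cn}\|h\|_{A_0+1}\big).
\end{split}
\end{equation}
The term $P=G$ is $I_w^{T_n}(h)$.

\begin{prop}\label{prop-poly}
For every weight $w$ and $h\in\cB_{A_0+1}$ there is a unique polynomial $T\mapsto J_w^T(h)$ such that
\[
|I_w^T(h)-J_w^T(h)|\ll(1+\|T\|)^re^{-cd(T)}\|h\|_{A_0+1}\qquad\text{for }d(T)\ge C.
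\]
It has degree $\le r$, and the constants do not depend on $w$.
\end{prop}

\begin{proof}
A polynomial which tends to zero uniformly on $\square_n$ vanishes, which gives uniqueness. The case $r=0$ is trivial. By density and \eqref{extrap} we may assume that $h\in C_c^\infty(G_\infty)$ has norm one. For $y=1$ the sum in \eqref{basic} is a polynomial $p_n(T)$ of degree $\le r$. On $\square_{n+n_0+1}$ we have $|p_{n+1}-p_n|\ll n^re^{-cn}$. By \eqref{extrap}, $|p_{n+1}(T)-p_n(T)|\ll(n+\|T\|)^re^{-cn}$ for all $T$. Hence $p_n$ converges to a polynomial $J_w^T(h)$, and $J_w^T(h)-p_n(T)$ satisfies the same bound. Take $n=\lfloor d(T)\rfloor-n_0$ in \eqref{basic}.
\end{proof}

We remove the contribution of the identity and put
\[
J'_w(h)=J_w^{T_*}(h)-v(w)h(1).
\]
Let $\eta_A(w)$ be the norm of $J'_w$ as a linear form on $\cB_A$. Apply \eqref{extrap} to the polynomial $J_w^T(h)-v(w)h(1)$. By Proposition \ref{prop-poly} and \eqref{major}, for all $n\ge C$,
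\begin{equation}\label{eta}
\eta_A(w)\ll e^{-cn}+\sup_{T\in\square_n}\int_{[G]}F(x,T)\sum_{\gamma\ne1}w(x_f,\gamma)e^{-A|x^{-1}\gamma x|}\,dx.
\end{equation}
Here $c$ does not depend on $A$. In particular $\eta_A(w)\ll1$.

\section{Homogeneity of the unipotent contribution}\label{sec-unip}

Let $\cN\subset\gf$ be the cone of nilpotent matrices, and let $\cE f(Y)=\frac d{ds}f(sY)|_{s=1}$ be the Euler operator on $\gf$. In this section $b,b_1,b_2,b_G$ denote monic polynomials in one variable with all roots in $\frac12\Z$. The following argument goes back to Harish-Chandra; compare \cite[\S8.3]{Wa}.

\begin{lem}\label{lem-HC}
For every $m$ there is $b$ such that $D\circ b(\cE)=0$ for all $\Ad(G_\infty)$-invariant distributions $D$ on $\gf$ of order $\le m$ with support in $\cN$.
\end{lem}

\begin{proof}
The transpose of $\cE$ is $-\cE-\dim\gf$. So we may regard $D$ as a generalized function and look for $b$ with $b(\cE)D=0$. Order the finitely many $G_\infty^0$-orbits $\mathcal O_1,\mathcal O_2,\dots$ in $\cN$ so that each $Z_i=\mathcal O_1\cup\dots\cup\mathcal O_i$ is closed. Suppose that $D$ is supported in $Z_i$.

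Choose an $\mathfrak{sl}_2$-triple $(e,H,e')$ with $e\in\mathcal O_i$ (the zero triple if $e=0$). The slice $S=e+\ker(\operatorname{ad}e')$ is transversal to $\mathcal O_i$ at $e$ and has complementary dimension. Near $e$, the invariant distribution $D$ has a restriction to $S$ of order $\le m$, and it is determined by this restriction. The restriction is supported at $e$, so it is a combination of derivatives of $\delta_e$ of order $\le m$.

On invariant distributions $\cE$ acts as the vector field $Y\mapsto Y-\frac12[H,Y]$. This field is tangent to $S$. In linear coordinates on $S$ centered at $e$ it is diagonal, with weights in $\frac12\Z$. The monomial derivatives of $\delta_e$ are therefore eigenvectors with eigenvalues in $\frac12\Z$. Hence there is $b_1$, depending only on $i$ and $m$, such that $b_1(\cE)D$ vanishes near $e$. This distribution is invariant, has order $\le m+\deg b_1$, and is supported in $Z_{i-1}$. The lemma follows by induction on $i$.
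\end{proof}

Elements of $\Gamma_x$ have integral characteristic polynomials. Choose a smooth function with compact support on the space of monic real polynomials of degree $q$, which is $1$ at $(z-1)^q$ and $0$ at all other integral points. Let $\psi(g)$ be its value at the characteristic polynomial of $g$. Then $\psi$ is a smooth class function, and on each $\Gamma_x$ it is the characteristic function of the unipotent elements.

We say that $h\in C_c^\infty(G_\infty)$ and $f\in C_c^\infty(\gf)$ \emph{match} if $h(e^Y)=f(Y)$ for all $Y\in\cN$. On unipotent matrices the logarithm is a polynomial map. So every $h$ has a matching $f$, and every $f$ has a matching $h$. If $f$ is supported in a fixed compact set, we can take $\|h\|_A\ll\|f\|_{C^1}$. For matching functions put
\[
\Theta_w^T(f)=J_w^T(\psi h).
\]
This is well defined, since $I_w^T(\psi h)$ depends only on $f|_{\cN}$. By Proposition \ref{prop-poly} and \eqref{extrap}, $\Theta_w^T$ is a distribution of order $\le1$ with support in $\cN$.

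\begin{prop}\label{prop-hom}
There is $b_G$ such that $\Theta_w^T\circ b_G(\cE)=0$ for all weights $w$ and all $T$.
\end{prop}

\begin{proof}
We use induction on $r$. For $P=MU$, $k\in\K_\infty$, and $Y$ in the Lie algebra of $M(\R)^1$, put
\[
f_{P,k}(Y)=\int_{\uf}f\big(\Ad(k^{-1})(Y+Z)\big)\,dZ.
\]
If $Y$ is nilpotent, then $Z\mapsto e^{-Y}e^{Y+Z}$ is a measure preserving bijection from $\uf$ to $U(\R)$. So $f_{P,k}$ matches $h_{P,k}$ whenever $f$ matches $h$. Moreover $(\psi h)_{P,k}=\psi h_{P,k}$, and integration by parts gives $(\cE f)_{P,k}=(\cE-\dim U)f_{P,k}$. Let
\[
b_1(z)=\prod_{P\ne G}b_{M_P}(z+\dim U_P).
\]
Let $f'=b_1(\cE)f$, and let $h'$ match $f'$. For $P\ne G$ the induction hypothesis gives $J^T_{w_P}(\psi h'_{P,k})=0$ for all $T$. By Proposition \ref{prop-poly} for $M_P$, it follows that $I^{T_n^P}_{w_P}(\psi h'_{P,k})=O(e^{-cn})$, uniformly in $k$.

Now apply \eqref{basic} to $\psi h'$ with $T\in\square_{2n}$, and use Proposition \ref{prop-poly} for $G$. For each $y\in G_\infty$ we get
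\[
\sup_{T\in\square_{2n}}\big|\Theta_w^T(f'\circ\Ad(y))-\Theta_w^{T_n}(f')\big|\longrightarrow0\qquad(n\to\infty).
\]
So the oscillation of the polynomial $T\mapsto\Theta_w^T(f'\circ\Ad(y))$ on $\square_{2n}$ tends to zero, and this polynomial is constant. Its value is $\lim_n\Theta_w^{T_n}(f')$, which does not depend on $y$. Since $\cE$ commutes with $\Ad(y)$, the distribution $\Theta_w^T\circ b_1(\cE)$ is invariant. It has order $\le1+\deg b_1$. Lemma \ref{lem-HC} provides a polynomial $b_2$, independent of $w$, and we take $b_G=b_1b_2$. For $r=0$ the same argument applies with $b_1=1$.
\end{proof}

From now on put $b(z)=zb_G(z)$ and $\Theta'_w(f)=\Theta_w^{T_*}(f)-v(w)f(0)$. Then $\Theta'_w\circ b(\cE)=0$.

Let $\Theta$ be any distribution with $\Theta\circ b(\cE)=0$. The function $s\mapsto\Theta(f(\cdot/s))$ is annihilated by $b(-s\frac d{ds})$. Solving this equation with initial values at $s=1$, we get
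\begin{equation}\label{dilate}
\Theta\big(f(\cdot/s)\big)=\sum_{0\le l<\deg b}\varphi_l(s)\,\Theta(\cE^lf),\qquad s>0.
\end{equation}
The $\varphi_l$ depend only on $b$. They are finite linear combinations of functions $s^j(\log s)^i$ with $j\in\frac12\Z$.

\section{The asymptotic behavior of the regularized trace}\label{sec-heat}

\subsection{Heat kernel estimates}
Let $H_t$ be the convolution kernel of $e^{-t\Delta_p(\tau)}$ on $\wX$, viewed as a function on $G_\infty$. Put $h_t=h_t^{\tau,p}=\tr H_t$ and $\lambda=\lambda(\tau)$. For $t\le1$, $H_t$ and its derivatives are $O(t^{-C}e^{-c|g|^2/t})$. We combine this with the standard parametrix (see \cite{Do}, \cite[Theorem 2.30]{BGV}, \cite[\S10]{MM17}). Given $\eps_1>0$, we get functions $a_j\in C_c^\infty(G_\infty)$, supported in $\{|g|<\eps_1\}$, such that for all $m$ and $A$
\begin{equation}\label{param}
\Big\|h_t-t^{-d/2}e^{-|g|^2/4t}\sum_{j=0}^ma_jt^j\Big\|_A\ll_{m,A}t^{m-d/2},\qquad0<t\le1.
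\end{equation}

\begin{lem}\label{lem-davies}
For $t\ge1$ and all $A$ we have $\|h_t\|_A\ll_Ae^{(A^2-\lambda)t}$.
\end{lem}

\begin{proof}
We use the method of Davies \cite{Da}. Let $\phi$ be a bounded Lipschitz function on $\wX$ with $|d\phi|\le A$. Let $u_t=e^{-t\Delta_p(\tau)}u_0$, and let $Q$ be the quadratic form of $\Delta_p(\tau)$. Then
\[
\tfrac12\tfrac d{dt}\|e^\phi u_t\|^2=-Q(e^\phi u_t)+\big\||d\phi|e^\phi u_t\big\|^2\le(A^2-\lambda)\|e^\phi u_t\|^2.
\]
Start with the columns of $H_{1/2}$ and let $\phi$ increase to $A|g|$. This gives $\|e^{A|g|}H_t\|_{L^2}\ll e^{(A^2-\lambda)t}$ for $t\ge1/2$. In the convolution $H_t=H_{t-1/2}*H_{1/2}$, left invariant derivatives fall on $H_{1/2}$. The lemma follows from the triangle inequality for $|\cdot|$ and the Cauchy--Schwarz inequality.
\end{proof}

Since $A$ is arbitrary, $h_t\in\cB_A$ for all $t>0$ and all $A$.

\subsection{Small time}
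Put $\phi(Y)=|e^Y|^2-\frac12B(Y,Y)$ for $Y\in\gf$. This is a smooth function. It equals $|e^Y|^2$ on $\cN$, since $B(Y,Y)=0$ for nilpotent $Y$. From $|e^Y|^2=\|Y_\pf\|^2+O(\|Y\|^3)$ we get $\phi(Y)=\frac12\|Y\|^2+O(\|Y\|^3)$. We fix $\eps_1$ so small that the following two conditions hold.
\begin{itemize}
\item[(a)] The set $\{Y\in\cN:|e^Y|\le\eps_1\}$ lies in an open ball on which $\phi(Y)\ge\frac14\|Y\|^2$.
\item[(b)] If $\gamma$ lies in a neat subgroup of some $\Gamma_x$ and $|x^{-1}\gamma x|<\eps_1$, then $\gamma$ is unipotent.
\end{itemize}
The sets in (a) are compact and shrink to $\{0\}$ as $\eps_1\to0$. In (b), the eigenvalues of $\gamma$ are the roots of a monic integral polynomial of degree $q$, and they have absolute value $\le e^{C\eps_1}$. There are only finitely many such polynomials. So for small $\eps_1$ the eigenvalues are roots of unity by Kronecker's theorem, and they equal $1$ by neatness.

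We call a bounded linear form $J$ on $\cB_A$ \emph{tame} if there is a distribution $\Theta$ on $\gf$ with $\Theta\circ b(\cE)=0$ such that $J(h)=\Theta(f)$ whenever $f$ and $h$ match and $h$ is supported in $\{|g|<\eps_1\}$. The tame forms constitute a vector space. For a neat covering $X$, the form $J'_{w_X}$ is tame with $\Theta=\Theta'_{w_X}$, by (b) and Proposition \ref{prop-hom}.

\begin{prop}\label{prop-small}
There are $i_0,j_0$ such that for every tame $J$ and every $m\ge1$
\[
J(h_t)=\sum_{j_0\le j\le4m}\ \sum_{i=0}^{i_0}c_{ij}(J)\,t^{j/4}(\log t)^i+O_m(\|J\|t^m),\qquad0<t\le1,
\]
with $|c_{ij}(J)|\ll_j\|J\|$.
\end{prop}

\begin{proof}
If $f$ is supported in a small ball about $0$, then $f\circ\log$ matches $f$, and $|\Theta(f)|\ll\|J\|\|f\|_{C^1}$. A general $f\in C_c^\infty(\gf)$ has a dyadic decomposition $f=\sum_{i\ge0}f_i(\cdot/2^i)$ with all $f_i$ supported in this ball. Each $C^l$-norm of $f_i$ is bounded by any given negative power of $2^i$ times a Schwartz seminorm of $f$. The $\varphi_l(2^i)$ grow at most like a fixed power of $2^i$. Hence \eqref{dilate} shows that $\Theta$ is tempered, and that $|\Theta(f)|\le\|J\|\,\mu(f)$ for a Schwartz seminorm $\mu$ which does not depend on $J$.

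By \eqref{param} it suffices to expand $J(e^{-|g|^2/4t}a)$, where $a$ is one of the $a_j$. Let $\chi$ be a smooth function supported in the ball of (a) and equal to $1$ on the set in (a). Put $s=\sqrt t$ and
\[
f_s(Y)=\chi(sY)\,a(e^{sY})\exp\big(-\phi(sY)/4s^2\big).
\]
Then $f_s(\cdot/s)$ matches $e^{-|g|^2/4t}a$. By Taylor's formula $\phi(sY)/s^2$ is smooth up to $s=0$. Each derivative of $f_s(Y)$ in $(s,Y)$ is bounded by a polynomial in $\|Y\|$ times $e^{-\|Y\|^2/16}$, uniformly for $0\le s\le1$. Thus $s\mapsto f_s$ is a smooth map from $[0,1]$ to the Schwartz space. By \eqref{dilate},
\[
J\big(e^{-|g|^2/4t}a\big)=\sum_l\varphi_l(s)\,\Theta(\cE^lf_s).
\]
The functions $s\mapsto\Theta(\cE^lf_s)$ are smooth on $[0,1]$, and each of their derivatives is $O(\|J\|)$. Their Taylor expansions at $s=0$ give the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm-trace}}
Let $w=w_X$. On $\Gamma\bs\wX$ the trace of the heat kernel at the diagonal point $z=\Gamma x\K_\infty$ is $\sum_{\gamma\in\Gamma}h_t(x^{-1}\gamma x)$. By \eqref{unfold} and Proposition \ref{prop-poly} the required polynomial is $\deg(X)J_w^T(h_t)$. Hence
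\begin{equation}\label{regtr}
\frac{\Trreg(e^{-t\Delta_p(\tau)})}{\vol(X)}=h_t(1)+\frac{J'_w(h_t)}{v(w)}.
\end{equation}
Let $X=X(K)$ and $f=h_t\otimes\mathbf 1_K/\vol(K)$. Then \eqref{unfold} equals $\int_{[G]}F(x,T)\sum_{\gamma\in G(\Q)}f(x^{-1}\gamma x)\,dx$. All derivatives of $f$ are integrable. By the main result of \cite{FL16}, this integral differs from Arthur's polynomial $J^T(f)$ by $O_f((1+\|T\|)^Ce^{-d(T)})$. So the two polynomials coincide. The regularized trace of \cite{MM23} is by definition $J^{T_*}(f)$, which proves (1).

Part (2) follows from \eqref{regtr}, \eqref{param} and Proposition \ref{prop-small}.

For (3) let $k_t(z,z')$ be the heat kernel of $X$, and let $(e_i)$ be an orthonormal basis of the fiber at $z$. For $t\ge1$ the spectral theorem gives
\[
0\le\tr k_t(z,z)=\sum_i\big\|e^{-(t-1)\Delta_p(\tau)/2}k_{1/2}(\cdot,z)e_i\big\|^2\le e^{-\lambda(t-1)}\tr k_1(z,z).
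\]
We integrate over $X^T$ and obtain
\[
0\le I_w^T(h_t)\le e^{-\lambda(t-1)}I_w^T(h_1)\ll(1+\|T\|)^re^{-\lambda t}.
\]
Let $A=A_0+1$, let $c,C$ be as in Proposition \ref{prop-poly}, and put $n=\lceil C+A^2t/c\rceil$. For $T\in\square_n$ that proposition and Lemma \ref{lem-davies} give
\[
|J_w^T(h_t)|\ll n^re^{-\lambda t}+n^re^{-cn}e^{(A^2-\lambda)t}\ll t^re^{-\lambda t}.
\]
By \eqref{extrap} the same bound holds at $T_*$. This proves (3).\qed

Since $0\le h_t(1)\le e^{-\lambda(t-1)}h_1(1)$ by the same argument on $\wX$, we also have
\begin{equation}\label{large}
|J'_{w_X}(h_t)|\ll t^re^{-\lambda t},\qquad t\ge1.
\end{equation}

\section{Approximation of $L^2$-analytic torsion}\label{sec-approx}

Assume $\lambda>0$. If $J$ is tame and the functions $J(h_t^{\tau,p})$ decay exponentially as $t\to\infty$, put
\[
\cT(J)=\frac12\sum_p(-1)^pp\,\FP_{s=0}\left(\frac1{s\Gamma(s)}\int_0^\infty J(h_t^{\tau,p})t^{s-1}dt\right).
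\]
We split the integral at $t=1$. Proposition \ref{prop-small} with $m=1$ shows that
\begin{equation}\label{Tbound}
|\cT(J)|\ll\|J\|+\sum_p\int_1^\infty|J(h_t^{\tau,p})|\,\frac{dt}t.
\end{equation}
Let $X$ be a neat covering and $w=w_X$. By \eqref{deftor} and \eqref{regtr},
\begin{equation}\label{diff}
\frac{\log T_X(\tau)}{\vol(X)}-t^{(2)}_{\wX}(\tau)=\frac{\cT(J'_w)}{v(w)}.
\end{equation}
For $t\ge1$, Lemma \ref{lem-davies} gives $|J'_w(h_t)|\ll\eta_A(w)e^{(A^2-\lambda)t}$. Put $a=\min(1,\lambda/2A^2)$. The weighted geometric mean of this bound and \eqref{large} is $O(\eta_A(w)^at^re^{-\lambda t/2})$. Since $\eta_A(w)\ll1$, we conclude that for each $A\ge A_0+1$
\begin{equation}\label{key}
\left|\frac{\log T_X(\tau)}{\vol(X)}-t^{(2)}_{\wX}(\tau)\right|\ll\eta_A(w_X)^a.
\end{equation}

\subsection{Proof of Theorem \ref{thm-main}}
Take $A=A_0+1$ and put $\xi=\vol(X_{<R})/\vol(X)+e^{-R}$. As in \eqref{unfold}, the integral in \eqref{eta} is $\deg(X)^{-1}$ times the integral over $X^T$ of the function
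\[
z\longmapsto\sum_{\gamma\in\Gamma_i\setminus\{1\}}e^{-A\dist(z,\gamma z)},\qquad z\in\Gamma_i\bs\wX.
\]
This function is at most $\Phi$ everywhere, and at most $e^{-R}\Phi$ outside $X_{<R}$. By \eqref{major} we get $\eta_A(w_X)\ll e^{-cn}+e^{Cn}\xi$ for all $n$ above a fixed bound. Choosing $n=(c+C)^{-1}\log(1/\xi)+O(1)$ gives $\eta_A(w_X)\ll\xi^{c/(c+C)}$. Now apply \eqref{key}.\qed

\subsection{Proof of Corollary \ref{cor-conj}}
For large $j$ we have $K_j\subset\K(N_j)$ with $N_j\to\infty$, and this is all we use. In particular $X(K_j)$ is a neat covering. Fix $R$ and $T$, and a compact subset of $G(\A)^1$ whose image contains $X_0^T$. Only finitely many $\gamma\in G(\Q)$ satisfy $\gamma\in\Gamma_x$ and $|x^{-1}\gamma x|\le2R$ for some $x$ in this set. For large $N$, none of them other than $1$ satisfies $x_f^{-1}\gamma x_f\in\K(N)$. Since $\K(N)$ is normal in $\K_f$, the set $X(K_j)_{<R}$ is disjoint from $X(K_j)^T$ for large $j$. By \eqref{major} its relative volume is then $O(e^{-cd(T)})$. As $T$ is arbitrary, Theorem \ref{thm-main} applies.\qed

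\subsection{Proof of Corollary \ref{cor-power}}
Let $\Gamma=G(\Q)\cap K$, where $K\subset\K_f$ has level $N=\prod p^{n_p}$, and let $X=\Gamma\bs\wX$. By strong approximation $X_0=G(\Z)\bs\wX$ and $w_X(1,\gamma)=\vol\{k\in\K_f:k^{-1}\gamma k\in K\}$.

Fix a $\K_f$-stable lattice in the rational Lie algebra. For an ideal $\mathfrak h$ let $\mathrm{pr}_{\mathfrak h}$ be the projection onto it. Let $l_p(\gamma)$ be the largest $l$ such that $(\Ad\gamma-1)\mathrm{pr}_{\mathfrak h}\equiv0\pmod{p^l}$ for some non-zero ideal $\mathfrak h$ defined over $\Q_p$. Finis and Lapid \cite[\S5]{FL18} proved that there are $\eps,\eps'>0$, independent of $K$ and $\gamma\in G(\Z)$, with
\[
w_X(1,\gamma)\ll\prod_{p\mid N:\ l_p(\gamma)<\eps'n_p}p^{-\eps n_p}.
\]
The right hand side is at most $N^{-\eps}\big(\prod_pp^{\max(l_p(\gamma),0)}\big)^{\eps/\eps'}$.

Let $\gamma$ be non-central. The absolutely simple ideals $\mathfrak h$ are defined over a fixed number field and are Galois conjugate. So each $(\Ad\gamma-1)\mathrm{pr}_{\mathfrak h}$ has a non-zero matrix entry. Clear a fixed denominator and multiply the norms of these entries. We get a non-zero integer of size $O(e^{C|\gamma|})$, which is divisible by $p^{l_p(\gamma)}$ whenever $l_p(\gamma)>0$. Since $[G(\Z):\Gamma]\le N^{q^2}$, it follows that
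\[
w_X(1,\gamma)\ll e^{C|\gamma|}\vol(X)^{-c}.
\]
This holds for all $\gamma\ne1$, because a neat subgroup meets the finite center trivially.

For $T\in\square_n$, reduction theory shows that each point of $X_0^T$ has a representative $x\in G_\infty$ with $|x|\ll n$. Then $|\gamma|\le|x^{-1}\gamma x|+O(n)$. For a sufficiently large fixed $A$, \eqref{eta} and \eqref{major} give $\eta_A(w_X)\ll e^{-cn}+e^{Cn}\vol(X)^{-c}$. We optimize $n$ as before and apply \eqref{key}.\qed

\section{Principal congruence subgroups}\label{sec-princ}

In this section $r\ge1$, and we prove Theorem \ref{thm-sharp}. For $N\ge1$ let $w_N(x,\gamma)$ be $\mathbf 1_{\K(N)}(x^{-1}\gamma x)$ divided by the number of components of $X_0$. For $N\ge3$ this is the weight of $X(N)$. The number $v=v(w_N)$ does not depend on $N$.

\subsection{The upper bound}
\begin{lem}\label{lem-roots}
Let $\Psi(H)=\sum_{\alpha>0}m_\alpha\min(\alpha(H),1)$. On the set of dominant $H$ with $\max_{\alpha>0}\alpha(H)\ge1$ we have $\Psi\ge\kappa$. The points where equality holds lie on finitely many lines.
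\end{lem}

\begin{proof}
There is an irreducible component, with positive roots $\Sigma^+$ and highest root $\beta$, such that $\beta(H)\ge1$. Put $H'=H/\beta(H)$. Then $\alpha(H')\le\min(\alpha(H),1)$ for $\alpha\in\Sigma^+$. The reflection $s_\beta$ fixes the roots orthogonal to $\beta$ and makes all other roots of $\Sigma^+$ negative. Hence
\[
\sum_{\alpha\in\Sigma^+,\ \alpha\not\perp\beta}m_\alpha\alpha=\rho-s_\beta\rho=\rho(\beta^\vee)\beta.
\]
It follows that
\[
\Psi(H)\ge\sum_{\alpha\in\Sigma^+}m_\alpha\alpha(H')=\rho(\beta^\vee)+\sum_{\alpha\in\Sigma^+,\ \alpha\perp\beta}m_\alpha\alpha(H')\ge\kappa.
\]
Suppose that $\Psi(H)=\kappa$. Then all simple roots orthogonal to $\beta$, including those of other components, vanish on $H$. Write $\beta=\sum n_\alpha\alpha$ in terms of simple roots. From $2=\sum n_\alpha\alpha(\beta^\vee)$ we see that at most two simple roots are not orthogonal to $\beta$. So $H$ lies in a fixed subspace of dimension $\le2$. If $\beta(H)=1$, it lies on a fixed line. If $\beta(H)>1$, equality in the first step forces $\alpha(H')\in\{0,1\}$ for all $\alpha\in\Sigma^+$, which leaves finitely many possibilities for $H'$.
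\end{proof}

\begin{prop}\label{prop-eta}
If $A$ is sufficiently large, then $\eta_A(w_N)\ll N^{-\kappa}\log N$ for $N\ge3$.
\end{prop}

\begin{proof}
We may assume that $N$ is large. In \eqref{eta} choose $n\asymp\log N$ with $e^{-cn}\le N^{-\kappa}$. For $T\in\square_n$ put
\[
\mathcal I(R)=\int_{[G]}F(x,T)\,\#\{\gamma\ne1:\ x_f^{-1}\gamma x_f\in\K(N),\ |x^{-1}\gamma x|\le R\}\,dx.
\]
There is $C_1>0$ such that for $0\le R\le R_N:=(\log N)/2C_1$ we can apply Lemma \ref{lem-count} with $\eps\asymp e^{C_1R}/N$. We insert the result in \eqref{siegel}, where the integrand becomes $\prod_{\alpha>0}\max(e^{-\alpha(H)},\eps)^{m_\alpha}$. Put $L=\log(1/\eps)-C$ with $C$ large, so that $L\asymp n$. Substituting $T_-+LH$ for $H$, we obtain
\[
\mathcal I(R)\ll L^r\int_{\mathcal P}e^{-L\Psi(H)}\,dH,
\]
where $\mathcal P$ is the set of dominant $H$ with $1\le\max_{\alpha>0}\alpha(H)\le C_2$, for a fixed $C_2$.

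The set $\mathcal P$ is a finite union of compact convex polytopes on which $\Psi$ is affine. By Lemma \ref{lem-roots}, $\Psi(H)\ge\kappa+c\dist(H,\mathcal Z)$ on $\mathcal P$, where $\mathcal Z$ is a finite union of lines. So the last integral is $O(L^{1-r}e^{-\kappa L})$, and
\[
\mathcal I(R)\ll e^{\kappa C_1R}N^{-\kappa}\log N.
\]
For $A>\kappa C_1$ the sum of $e^{-AR}\mathcal I(R)$ over the integers $0\le R\le R_N$ is therefore $O(N^{-\kappa}\log N)$. By \eqref{major}, the terms of \eqref{eta} with $|x^{-1}\gamma x|>R_N-1$ contribute $O(n^re^{-(A-A_0)R_N})$. This is $O(N^{-\kappa})$ for large $A$.
\end{proof}

\subsection{The expansion}
Fix $\nu>\kappa$ and put $J_N^{\mathrm{unip}}(h)=J'_{w_N}(\psi h)$. Since $\|\nabla\psi(g)\|\ll e^{C|g|}$, this is a bounded form on $\cB_A$ for large $A$. It is tame, because $J_N^{\mathrm{unip}}(h)=\Theta'_{w_N}(f)$ for matching functions.

Let $\gamma$ be a non-unipotent element with $x_f^{-1}\gamma x_f\in\K(N)$. Its characteristic polynomial is congruent to $(z-1)^q$ modulo $N$ and different from it. Hence $|x^{-1}\gamma x|\ge c\log N-C$. By \eqref{major} we get $|I^T_{w_N}((1-\psi)h)|\ll n^rN^{-c(A-A_0)}\|h\|_A$ for $T\in\square_n$. Take for $n$ a large multiple of $\log N$, and use Proposition \ref{prop-poly} and \eqref{extrap}. It follows that
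\begin{equation}\label{nonunip}
\|J'_{w_N}-J_N^{\mathrm{unip}}\|\ll N^{-\nu}
\end{equation}
on $\cB_A$, if $A$ is large in terms of $\nu$. We fix such an $A$, for which Proposition \ref{prop-eta} also holds, and put $\lambda_\nu=A^2$.

Next we trade the level for a dilation. Let $Y$ be a nilpotent $q\times q$ matrix over $\Q_p$. If $p\mid N$ or $p>q$, the series for $\exp$ and $\log$ show that $e^Y\in1+NM_q(\Z_p)$ if and only if $Y\in NM_q(\Z_p)$. For any $p$, the condition $e^Y\in\GL(q,\Z_p)$ does not change when $Y$ is multiplied by a unit. Put $N_1=\gcd(N,q!)$. Checking each prime, we find that $w_N(x,e^Y)=w_{N_1}(x,e^{(N_1/N)Y})$ for all rational nilpotent $Y$. Therefore
\[
\Theta'_{w_N}(f)=\Theta'_{w_{N_1}}\big(f(\cdot/s)\big),\qquad s=N_1/N.
\]
Fix $N_1$, and let $N$ run over the infinite set of integers with $\gcd(N,q!)=N_1$. By \eqref{dilate},
\begin{equation}\label{expand}
J_N^{\mathrm{unip}}=\sum_{j,i}N^{-j}(\log N)^iJ_{j,i}
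\end{equation}
on $C_c^\infty(G_\infty)$. The sum is finite, $j\in\frac12\Z$, and the linear forms $J_{j,i}$ depend only on $N_1$. The functions $N^{-j}(\log N)^i$ are linearly independent on this set of integers. So each $J_{j,i}$ is a finite linear combination of forms $J_N^{\mathrm{unip}}$. In particular it is bounded and tame, and \eqref{expand} holds on $\cB_A$. By Proposition \ref{prop-eta} and \eqref{nonunip}, $J_{j,i}=0$ if $j<\kappa$, and also if $j=\kappa$ and $i>1$.

If $\lambda(\tau)>\lambda_\nu$, then Lemma \ref{lem-davies} and \eqref{Tbound} give $|\cT(J)|\ll\|J\|$ for all tame $J$. The expansion in Theorem \ref{thm-sharp} now follows from \eqref{diff}, \eqref{nonunip} and \eqref{expand}, with
\[
P_j(z)=v^{-1}\sum_i\cT(J_{j,i})z^i.
\]

\subsection{Sharpness}
Let $G=\Res_{\Q(i)/\Q}\SL(2)$ with $G(\Z)=\SL(2,\Z[i])$. Then $\kappa=2$, $X_0$ has one cusp, and $\wX$ is hyperbolic $3$-space, which we give curvature $-1$. Put $u(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ and $\bar h(z)=\int_{\K_\infty}h(k^{-1}u(z)k)\,dk$.

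Let $h\in C_c^\infty(G_\infty)$ and let $N$ be large. Each unipotent $\gamma\ne1$ fixes exactly one point of $\mathbb P^1(\Q(i))$. By unfolding, the contribution of these elements to $I^T_{w_N}(h)$ is
\[
c_0\int_0^Y\sum_{a\in\Z[i]\setminus\{0\}}\bar h(Na/y)\,\frac{dy}{y^3}=\frac{c_0}{N^2}\int_0^{Y/N}\sum_{a\ne0}\bar h(a/y)\,\frac{dy}{y^3},
\]
where $c_0>0$ and $\log Y$ is an affine function of $T$. As $y\to\infty$, the last sum is $y^2\int_\C\bar h+O(1)$. Hence $J_{2,1}(h)=-c_0\int_\C\bar h(z)\,dz$. By continuity this also holds for $h_t$.

Let $\pi_{j,\xi}$ be the unitary principal series of $\SL(2,\C)$. Here $\xi\in\R$, and $j\in\frac12\Z$ labels the character $e^{ij\vartheta}$ of the group of matrices $\operatorname{diag}(e^{i\vartheta/2},e^{-i\vartheta/2})$. The Casimir eigenvalue of $\pi_{j,\xi}$ is $j^2-\xi^2-1$. The formula for induced characters \cite[Ch.~X]{Kn} and Fourier inversion on the diagonal torus give
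\[
\int_\C\bar h_t(z)\,dz=c_1\sum_j\int_\R\tr\pi_{j,\xi}(h_t)\,d\xi,\qquad c_1>0.
\]
The representation $\tau=\Sym^m$, $m\ge1$, has Casimir eigenvalue $m^2/2+m$. By Kuga's formula and Frobenius reciprocity, $\tr\pi_{j,\xi}(h_t^{\tau,p})$ equals $e^{-t(m^2/2+m+1-j^2+\xi^2)}$ times the multiplicity of $e^{-ij\vartheta}$ in $\Lambda^p\pf^*\otimes\tau$. The virtual representation $\sum_p(-1)^pp\,\Lambda^p\pf^*$ has character $e^{i\vartheta}-2+e^{-i\vartheta}$. Its product with the character of $\tau$ has coefficient $+1$ at $j=\pm(m/2+1)$, coefficient $-1$ at $j=\pm m/2$, and no other terms. Therefore
\[
\sum_p(-1)^pp\,J_{2,1}(h_t^{\tau,p})=-c_2\,t^{-1/2}\big(e^{-tm^2/4}-e^{-t(m+2)^2/4}\big),\qquad c_2>0.
\]
For $a>0$ the function $\frac1{s\Gamma(s)}\int_0^\infty t^{s-3/2}e^{-a^2t}dt$ takes the value $-2\sqrt\pi\,a$ at $s=0$. Hence $\cT(J_{2,1})=-\sqrt\pi\,c_2\ne0$.

Finally, $\Delta_p(\tau)$ is the Bochner Laplacian plus $m^2/2+m$ minus the Casimir operator of $\K_\infty$ on $\Lambda^p\pf^*\otimes\tau$. The latter is at most $(m/2+1)(m/2+2)$. So $\lambda(\Sym^m)\ge m^2/4-m/2-2$, which exceeds $\lambda_\nu$ for large $m$. For these $m$ we have $\deg P_2=1$. This completes the proof of Theorem \ref{thm-sharp}.\qed

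\end{document}
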